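\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\title{\bf A Lindemann-Weierstrass theorem for semiabelian varieties over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\p}{\mathfrak p}
\newcommand{\trdeg}{\mathrm{tr.deg.}}
\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a semiabelian variety over $\Qb$ whose abelian quotient has complex multiplication; the extension need not split. We prove that the exponential of a non-degenerate algebraic tangent vector is a generic point of $B$, and likewise for the universal vectorial extension of $B$. Complex multiplication can be replaced by a condition on the signature of the vector, which yields a Lindemann-Weierstrass theorem for some abelian varieties without complex multiplication. The proof combines $p$-th power maps, the product theorem, and the function field version of the statement.
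\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Statement of the results}

We view $\Qb$ inside $\C$. Consider a connected commutative algebraic group $G\neq 0$ over $\Qb$, its Lie algebra $LG$, its exponential map $\exp_G$, and a vector $x\in LG(\Qb)$ subject to

\medskip\noindent
$({\bf HX})$: no algebraic subgroup $H\neq G$ defined over $\Qb$ has $x\in LH$.

\medskip\noindent
As in \cite{BP}, $G$ is called {\it almost semi-abelian} if $\mathrm{Hom}(G,\G_a)=0$. For such a group one expects that
\begin{equation}\label{LW}
\trdeg\big(\Qb(\exp_G(x))/\Qb\big)=\dim G .
\end{equation}

For tori this is the Lindemann-Weierstrass theorem. After work of Chudnovsky \cite{Ch}, Philippon \cite{Ph83} and W\"ustholz \cite{Wu} proved it for powers of an elliptic curve with complex multiplication; their papers also treat certain one-parameter subgroups of abelian varieties of CM type. Bertrand and Pillay \cite{BP} asked how far (\ref{LW}) extends, and established its analogue for semiabelian varieties over function fields. Conjectures for split and non-split extensions of elliptic curves are formulated in \cite{BW} and \cite{Be1}, and the preprint \cite{Be2} announces the case of the product of a torus and a power of a CM elliptic curve.

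In December 2026, OpenAI announced proofs of Schanuel's conjecture and of a form of Grothendieck's period conjecture \cite{OAI}. We know these works only from the accounts in \cite{La} and \cite{Xi}, and do not use them. The first conjecture concerns tori and the second concerns periods of objects defined over $\Qb$, whereas (\ref{LW}) is about transcendental points on groups with an abelian part.

\medskip
We begin with a consequence of our main theorem. An abelian variety $A$ is said to have complex multiplication if $\mathrm{End}(A)\otimes\Q$ contains a commutative semisimple algebra of dimension $2\dim A$.

\begin{Corollary}\label{corCM}
Let $B/\Qb$ be a semiabelian variety whose maximal abelian quotient has complex multiplication, and let $\tilde B$ be its universal vectorial extension. Let $x\in LB(\Qb)$ satisfy $({\bf HX})$, and let $\tilde x\in L\tilde B(\Qb)$ be a lift of $x$. Then
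$$\trdeg\big(\Qb(\exp_{\tilde B}(\tilde x))/\Qb\big)=\dim\tilde B,\qquad
\trdeg\big(\Qb(\exp_{B}(x))/\Qb\big)=\dim B .$$
\end{Corollary}

Nothing is assumed about the extension class of $B$. In terms of Weierstrass functions, non-split extensions bring in the functions
$$f_q(z)=\frac{\sigma(z+q)}{\sigma(z)\sigma(q)}\,e^{-\zeta(q)z}.$$

\begin{Corollary}\label{corSerre}
Let $\wp$ have algebraic invariants and complex multiplication by a field $F$. Let $q_1,\dots,q_s$ be elliptic logarithms of $\Z$-linearly independent algebraic points. Let $\alpha_1,\dots,\alpha_n\in\Qb$ be linearly independent over $F$, and let $\beta_1,\dots,\beta_m\in\Qb$ be linearly independent over $\Q$. Then the $m+2n+sn$ numbers
$$e^{\beta_h},\quad \wp(\alpha_j),\quad \zeta(\alpha_j),\quad f_{q_i}(\alpha_j)\qquad(h\le m,\ j\le n,\ i\le s)$$
are algebraically independent.
\end{Corollary}

The proof uses less than complex multiplication. Let $A/\Qb$ be an abelian variety and $F\subset\mathrm{End}(A)\otimes\Q$ a commutative semisimple subalgebra containing $1$. For a character $\sigma:F\to\Qb$, let $LA_\sigma$ be the corresponding eigenspace of $LA$, and $r_\sigma$ its dimension. The pair $(r_\sigma,r_{\bar\sigma})$ is the signature of $\sigma$. We call $\sigma$ {\it definite} if $r_{\bar\sigma}=0$. A vector of $LA$ is {\it definite} if, for some choice of $F$, it lies in the sum of the $LA_\sigma$ with $\sigma$ definite. Our main result is the following.

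\begin{Theorem}\label{main}
Let $G/\Qb$ be almost semi-abelian, with maximal abelian quotient $A$. Let $x\in LG(\Qb)$ satisfy $({\bf HX})$ and have a definite image in $LA$. Then (\ref{LW}) holds.
\end{Theorem}

Definite vectors occur on abelian varieties of type IV which move in families, such as those in Andr\'e's example in \cite{BP}, \S 3.1. Here is a concrete case.

\begin{Corollary}\label{corJac}
Let $\lambda\in\Qb\setminus\{0,1\}$, and suppose that the Jacobian of the genus $4$ curve $y^5=u(u-1)(u-\lambda)$ does {\rm not} have complex multiplication. Let $\alpha,\beta\in\Qb$ be not both zero. If points $P_1,\dots,P_4$ of the curve, and paths leading to them, satisfy
$$\sum_{i=1}^4\int_\infty^{P_i}\Big(\frac{du}{y^2},\ \frac{du}{y^3},\ \frac{du}{y^4},\ \frac{u\,du}{y^4}\Big)=(0,0,\alpha,\beta),$$
then $u(P_1),\dots,u(P_4)$ are algebraically independent.
\end{Corollary}

The family is not isotrivial, so infinitely many algebraic $\lambda$ satisfy the hypothesis \cite{Ma}. To our knowledge, (\ref{LW}) had not been proved before for any non-isotrivial extension of an abelian variety by a torus, nor for any abelian variety without complex multiplication. We do not obtain it for all groups: elliptic curves without complex multiplication remain out of reach (see \S 5.2).

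\medskip
Theorem \ref{main} follows from a criterion which does not mention endomorphisms. Let $B$ be a semiabelian variety with toric part ${\cal T}$, and let $W\subset LB$ be a subspace containing $L{\cal T}$, all defined over a number field $k$. For almost every prime $\p$ of $k$, the reduction of $LB$ modulo $\p$ carries a $p$-th power map $u\mapsto u^{[p]}$, which is additive and $p$-semilinear. Let $\nu_\p$ be the rank of its restriction to the reduction of $W$. We do not require that the image lie in $W$. Put $\nu_\p=0$ at the remaining primes, put $n_\p=[k_\p:\Q_p]/[k:\Q]$, and consider the condition

\medskip\noindent
$({\bf HW})$: $\displaystyle\ \sum_{p\le T}\frac{\log p}{p}\sum_{\p\mid p}n_\p\nu_\p\ \le\ \Big(\frac{\dim W+\dim{\cal T}}{2}+o(1)\Big)\log T\quad$ as $T\to\infty$.

\medskip\noindent
This condition is unchanged by a finite extension of $k$.

\begin{Theorem}\label{tech}
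Let $G/\Qb$ be almost semi-abelian, with maximal semiabelian quotient $B$. Let $W\subset LB$ contain $L{\cal T}$ and satisfy $({\bf HW})$. If $x\in LG(\Qb)$ satisfies $({\bf HX})$ and projects into $W$, then (\ref{LW}) holds.
\end{Theorem}

\subsection{Organisation of the proofs}

For each large $T$ we put a norm on $W$ at every place, so that the exponential map is well behaved, up to order $T$, on the unit balls. The archimedean balls are large and the $p$-adic balls are small. Condition $({\bf HW})$ says that the two effects cancel in volume, as they do for Siegel's $E$-functions. It need not hold for the line spanned by $x$, and this forces us to work in several variables.

Suppose that $\exp_G(-x)$ lies on a proper subvariety $V$ of $G$ defined over $\Qb$. We construct a polynomial $P$ on $W\times G$ which vanishes to high order at $z=0$ on all the leaves $z\mapsto(z,v+\exp_G z)$, $v\in V$. Thanks to the cancellation, $P$ has very small height. One of these leaves passes through the algebraic point $(x,0)$, and the Schwarz lemma and the product formula make $P$ vanish to high order there too. A form of Roth's lemma shows that this is impossible. Hypothesis $({\bf HX})$ enters in this last step, through the function field theorem.

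Section 2 recalls the results that we quote. Section 3 deals with $p$-th power maps and the norms. Section 4 contains the construction of $P$ and the Roth lemma, and Section 5 the proof of Theorem \ref{tech}. The control of denominators by $p$-th power maps goes back to the Chudnovskys \cite{CC} and Bost \cite{Bo}, and Lemma \ref{siegel} uses the filtration of Bost's slope method. The use of an addition law in \S 5.1 is the trick of Baker, Coates and Anderson. Step 3 of \S 4.3 is a constant version of Lemma 5.1 of \cite{BP}.

\medskip
That Theorem \ref{tech} implies Theorem \ref{main} is the content of Proposition \ref{defHW}. We now deduce the corollaries.

\medskip\noindent
{\it Theorem \ref{main} $\Rightarrow$ Corollary \ref{corCM}}

\smallskip
If $\dim F=2\dim A$, then $H_1(A(\C),\Q)$ is free of rank one over $F$. Hence $r_\sigma+r_{\bar\sigma}=1$, and all vectors of $LA$ are definite. The group $\tilde B$ is almost semi-abelian, so its proper subgroups project onto proper subgroups of $B$. Thus $\tilde x$ satisfies $({\bf HX})$, and $\exp_{\tilde B}(\tilde x)$ is a generic point of $\tilde B$ over $\Qb$. Its image is then generic in $B$.

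\medskip\noindent
{\it Corollary \ref{corCM} $\Rightarrow$ Corollary \ref{corSerre}}

\smallskip
Let $B_0$ be the extension of the elliptic curve $E$ by $\G_m^s$ given by the $s$ points. In suitable algebraic coordinates, a one-parameter subgroup of $\tilde B_0$ is given by $(\wp,\wp',\zeta,f_{q_1},\dots,f_{q_s})$; see \cite{Wa}, \S 3.2. The $\beta_h$ and $\alpha_j$ therefore define a vector $x$ for the group $B=\G_m^m\times B_0^n$, and $\dim\tilde B=m+2n+sn$.

Suppose that $x\in LH$ with $H\neq B$. By the independence of the $\alpha_j$, $H$ projects onto $E^n$. So $B/H$ is a torus, and $d\chi(x)=0$ for a non-trivial character $\chi$ of $B$. As the $s$ points are independent, $B_0$ has no non-trivial character. Hence $\chi$ factors through $\G_m^m$, which contradicts the independence of the $\beta_h$.

\medskip\noindent
{\it Theorem \ref{main} $\Rightarrow$ Corollary \ref{corJac}}

\smallskip
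The field $F$ of fifth roots of unity acts on the Jacobian $J$, with $r_\sigma+r_{\bar\sigma}=2$ for all $\sigma$. The four forms are a basis of the holomorphic differentials, and $x=(0,0,\alpha,\beta)$ lies in an eigenspace of dimension $2$. So $x$ is definite.

Since $x$ is an eigenvector, the smallest abelian subvariety $A'$ with $x\in LA'$ is stable under $F$. If $A'\ne J$, then $A'$ and $J/A'$ are abelian surfaces with an action of $F$, and $J$ has complex multiplication. So $({\bf HX})$ holds, and the class of $P_1+\dots+P_4-4\infty$ is a generic point of $J$.

\section{Preliminaries}

\subsection{Heights}

For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends a usual one of $\Q$, the field $\C_v$ is the completion of an algebraic closure of $K_v$, and $n_v=[K_v:\Q_v]/[K:\Q]$. Sums $\sum_v n_v(\cdots)$ are taken over any number field containing the data. For a vector or a polynomial $P$, we write $|P|_v$ for the largest absolute value of a coefficient, and $h(P)=\sum_v n_v\log|P|_v$. The height $h({\cal S})$ of a subspace of $\Qb^N$ is that of its Pl\"ucker vector, computed with Euclidean norms at the infinite places.

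\begin{Fact}[absolute Siegel lemma; \cite{Zh}, \cite{DP}, Lemme 4.7]\label{absS}
A subspace ${\cal S}\subset\Qb^N$ of dimension $m\geq1$ contains a vector $P\neq0$ with $h(P)\le h({\cal S})/m+\log m+1$.
\end{Fact}

\begin{Fact}[absolute Minkowski theorem; \cite{RT}, Theorem 6.3]\label{absM}
Let $M_v\in GL_r(K_v)$ be matrices, almost all equal to the identity. Let $\|z\|_v$ be the maximum norm of $M_vz$ if $v$ is finite, and its Euclidean norm if $v$ is infinite. Then $\Qb^r$ has a basis $e_1,\dots,e_r$ with
$$\sum_j\sum_v n_v\log\|e_j\|_v\le \sum_v n_v\log|\det M_v|_v+r^2 .$$
\end{Fact}

\begin{Fact}[product theorem; \cite{Fa}, Theorems 3.1 and 3.3, see also \cite{Ev}]\label{prod}
Given $a\ge1$ and $\epsilon>0$, there is a constant $c$ with the following property. Let $N\in\Qb[Z_1,\dots,Z_a]$ be non-zero, of degree $\le d$, and vanish to order $\ge\epsilon d$ at $\xi\in\Qb^a$, where $d\geq 1$. Then $g(\xi)=0$ for a non-zero $g\in\Qb[Z_1,\dots,Z_a]$ with $\deg g\le c$ and $h(g)\le c(1+h(N)/d)$.
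\end{Fact}

This is the case of a single projective space. The theorem gives a proper subvariety through $\xi$ whose degree and height obey such bounds, and $g$ is a specialization of its Chow form.

\begin{Lemma}\label{units}
Let $(a_v)$ be real numbers, almost all zero, indexed by the places of $K$, with $\sum_v n_va_v=0$. There is $\beta\in\Qb^*$ such that $\sum_v n_v\big|\log|\beta|_v-a_v\big|\le1$.
\end{Lemma}
\begin{proof}
Let $S$ contain the support and the infinite places. The logarithmic vectors of the $S$-units form a lattice in the hyperplane $\sum_{v\in S}n_va_v=0$. Those of their roots are therefore dense in it.
\end{proof}

\subsection{Functions on almost semi-abelian varieties}

From now on $G$ is almost semi-abelian of dimension $n$, the vector $x$ satisfies $({\bf HX})$, and $\exp=\exp_G$. Let $\pi:G\to A$ be the maximal abelian quotient. Its kernel is ${\cal T}\times{\cal V}$, where ${\cal T}$ is a torus of dimension $\ell$ and ${\cal V}$ is a vector group, and $B=G/{\cal V}$. We write $z_A$ for the image in $LA$ of $z\in LG$. Put
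$$\theta=\exp(-x)\in G(\C).$$

We fix a number field $k\subset\C$ over which the data are defined. Choose a very ample line bundle ${\cal L}$ on $A$ and a $k$-rational section $s_0$ which vanishes neither at $0$ nor at $\pi(\theta)$. Let $U=\{s_0\neq0\}$. The open set $G_U=\pi^{-1}(U)$ is affine; let $R$ be its coordinate ring over $\Qb$, and $R_k$ its coordinate ring over $k$. Each $u\in LG$ defines an invariant derivation $\partial_u$ of $R$, and these derivations commute.

\begin{Lemma}\label{growth}
Let $\Psi\subset R$ be finite. There are an entire function $\vartheta$ on $LG(\C)$ with $\vartheta(0)=1$, and a constant $c$, such that for each $\psi\in\Psi$ the function $\vartheta(z)\psi(\exp z)$ is entire and bounded by $e^{c(1+|z|+|z_A|^2)}$.
\end{Lemma}
\begin{proof}
For large $m$, each $s=\psi\,\pi^*s_0^m$ is a section of $\pi^*{\cal L}^m$ on $G$. It lies in a finite-dimensional representation of ${\cal T}\times{\cal V}$. Periods of $A$ lift to periods of $G$, so any $z$ can be written as $z_1+\omega+z_0$, where $z_1\in L({\cal T}\times{\cal V})$ is $O(1+|z|)$, $\omega$ is a period and $z_0$ is bounded. For a hermitian metric on ${\cal L}$ we get $\|s(\exp z)\|\le e^{O(1+|z|)}$.

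By the theory of theta functions, $\exp_A^*{\cal L}$ has a holomorphic trivialization $\varepsilon$ with $\big|\log\|\varepsilon\|\big|=O(1+|z_A|^2)$. Take for $\vartheta$ a constant multiple of $(s_0/\varepsilon)^m$.
\end{proof}

The lemma applies equally at each infinite place of $k$. We next recall the functional Lindemann-Weierstrass theorem for constant groups, which originates with Ax \cite{Ax}.

\begin{Fact}[\cite{BP}, Proposition 4.3]\label{ALW}
Let $\Gamma\subset LG(\C)$ be an irreducible algebraic curve through $0$ and $x$, and let $g\in G(\C)$. As $z$ runs over any local branch of $\Gamma$, the points $(z,g+\exp z)$ are Zariski dense in $\Gamma\times G$.
\end{Fact}

The hypothesis in \cite{BP} is that the generic point $z$ of $\Gamma$ is not constant modulo $LH$, for any proper algebraic subgroup $H$ defined over the algebraic closure of $\C(\Gamma)$. It holds here. Indeed, the image $H'$ of such an $H$ in $B$ is proper, because $G$ has no additive quotient, and it is defined over $\Qb$ by rigidity. If $z$ were constant modulo $LH'$, evaluation at $0$ and $x$ would contradict $({\bf HX})$.

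\begin{Fact}[zero estimate; \cite{Ph86}, Th\'eor\`eme 2.1]\label{zero}
Let $H$ be a semiabelian variety in a projective space, and $y$ a non-constant rational function on $H$, regular at $0$. There is an integer $c_0\geq2$ with the following property. Let $u\in LH$, and let $p_0,\dots,p_3$ be polynomials of degree $\le L$, not all zero, where $L\geq1$. If $\sum_ip_i(Z)\,y(\exp_H Zu)^i$ vanishes to order $>c_0L$ at $Z=0$, then $u\in LH_1$ for a proper connected subgroup $H_1\subset H$ of degree $\le c_0$.
\end{Fact}

To obtain this, apply Philippon's theorem to $\G_a\times H$ and the direction $(1,u)$. The obstructing subgroup is a product, since $H$ is semiabelian. For large $c_0$, his inequality forces it to be tangent to $(1,u)$, so to have the form $\G_a\times H_1$, and then bounds $\deg H_1$. We recall that $H$ has only finitely many connected subgroups of bounded degree.

\section{The $p$-th power maps}

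\subsection{Definite vectors and $({\bf HW})$}

\begin{Proposition}\label{defHW}
Let $F\subset\mathrm{End}(A)\otimes\Q$ be as in \S 1.1, and let $W_A$ be the sum of the $LA_\sigma$ with $\sigma$ definite. Then the inverse image $W$ of $W_A$ in $LB$ satisfies $({\bf HW})$.
\end{Proposition}
\begin{proof}
We may assume that $k$ is Galois over $\Q$, that it contains all the $\sigma(F)$, and that the action of $F$ is defined over $k$. Let ${\cal O}=F\cap\mathrm{End}(A)$. For almost all $\p$, the reductions of the $LA_\sigma$ are the eigenspaces of ${\cal O}$ in the reduction of $LA$.

Let $\phi_\p\in\mathrm{Gal}(k/\Q)$ be the Frobenius element. If $u$ is in the reduction of $LA_\sigma$ and $\gamma\in{\cal O}$, then
$$\gamma(u^{[p]})=(\gamma u)^{[p]}=\sigma(\gamma)^p\,u^{[p]} .$$
So $u^{[p]}$ lies in the reduction of $LA_{\phi_\p\sigma}$. As $LB\to LA$ commutes with $p$-th powers and has a kernel of dimension $\ell$,
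$$\nu_\p\le \ell+\sum_{\sigma\ \mathrm{definite}}r_{\phi_\p\sigma}.$$

The number $r_\sigma+r_{\bar\sigma}$ is the multiplicity of $\sigma$ in the rational representation $H_1(A(\C),\Q)$, so it is constant on Galois orbits. Pairing each $\phi$ with its composite with complex conjugation, we see that the mean of $r_{\phi\sigma}$ over $\phi\in\mathrm{Gal}(k/\Q)$ is $(r_\sigma+r_{\bar\sigma})/2$. For definite $\sigma$ this is $r_\sigma/2$. By Chebotarev's theorem, the left side of $({\bf HW})$ is at most $(\ell+\frac12\dim W_A+o(1))\log T$. Since $\dim W=\ell+\dim W_A$, this is the required bound.
\end{proof}

\subsection{The norms}

Until the end of \S 5.1 we assume the hypotheses of Theorem \ref{tech}. We lift $W$ to a subspace of $LG$, still called $W$, which contains $L{\cal T}$ and $x$. This is possible because $x_A\ne0$, unless $G={\cal T}$. Thus $W\cap L{\cal V}=0$. Let $r=\dim W$. Fix a $k$-basis $w_1,\dots,w_r$ of $W$ whose first $\ell$ elements span $L{\cal T}$, and let $|z|_v$ be the maximum norm in this basis.

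Spread out $G$, $B$, ${\cal V}$, $G_U$ and $W$ over the ring of integers of $k$. Call $\p$ {\it good} if it is unramified over $\Q$ and lies outside a finite set, beyond which the models are smooth and the $w_i$ reduce to a basis of the reduction of $W$. For good $\p$, choose a basis $u_1,\dots,u_r$ of the $\p$-adic lattice spanned by the $w_i$ such that
\begin{equation}\label{kernel}
u_i^{[p]}\in L{\cal V}\pmod\p\qquad\text{for } i>\nu_\p .
\end{equation}
It exists by the definition of $\nu_\p$.

Let $T$ be a large integer. We define norms on $W\otimes\C_v$, depending on $T$, as follows.
\begin{itemize}
\item If $v$ is infinite, $\ \|\sum z_iw_i\|_v^2=T^{-2}\sum_{i\le\ell}|z_i|_v^2+T^{-1}\sum_{i>\ell}|z_i|_v^2$.
\item If $v$ lies over a good $\p$ with $p\le T$, then $\|\sum z_iu_i\|_v$ is the maximum of the $p^{1/(p-1)}|z_i|_v$ for $i\le\nu_\p$ and of the $|z_i|_v$ for $i>\nu_\p$.
\item At the other places, $\|z\|_v=|z|_v$.
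\end{itemize}
Note that
\begin{equation}\label{compare}
\begin{aligned}
T^{-1}|z|_v&\le\|z\|_v\le rT^{-1/2}|z|_v&&(v\mid\infty),\\
|z|_v&\le\|z\|_v\le p^{1/(p-1)}|z|_v&&(v\mid p,\ p\le T).
\end{aligned}
\end{equation}
Over the field obtained from $k$ by adjoining the $p^{1/(p-1)}$ with $p\le T$, these norms have the shape required in Fact \ref{absM}. By $({\bf HW})$, the determinant term there is
\begin{equation}\label{volume}
\Delta_T=\sum_{p\le T}\frac{\log p}{p-1}\sum_{\p\mid p\ \mathrm{good}}n_\p\nu_\p-\frac{r+\ell}{2}\log T\ \le\ o(\log T).
\end{equation}
Constants implied in $O(\cdot)$ and $o(\cdot)$ never depend on $T$, nor on the number fields which vary with $T$.

\subsection{Taylor coefficients}

For $\psi\in R$, let $\psi_b$ be the homogeneous part of degree $b$ in the expansion of $\psi(\exp z)$ on $W$.

\begin{Lemma}\label{local}
Let $\Psi\subset R_k$ be finite. There are numbers $c_v\ge1$, depending on $T$ and on the place of $k$ below $v$, with $\sum_vn_v\log c_v=O(T)$, and such that the following hold for all $b\le T$.

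(i) If $v$ is finite, then $|\psi_b(z)|_v\le c_v\|z\|_v^b$ for $\psi\in\Psi$ and $z\in W\otimes\C_v$.

(ii) Let $v$ be any place. Let $e_1,\dots,e_s\in W\otimes\C_v$, with $s\le r$, and let $\rho>0$ satisfy $\rho\|e_i\|_v\le1$ for all $i$. Let $P=(p_\psi)_{\psi\in\Psi}$ be polynomials in $\C_v[Z_1,\dots,Z_s]$ of degree $\le L\le T$. Suppose that
$$f(Z)=\sum_\psi p_\psi(Z)\,\psi\Big(\exp\sum_iZ_ie_i\Big)$$
has order $\ge b$ at $0$. Then its coefficients of degree $b$ are at most $c_v\,\rho^{-b}\max(1,\rho)^L|P|_v$.
\end{Lemma}
\begin{proof}
(i) In any basis $u$ of $W\otimes\C_v$,
$$\psi\Big(\exp\sum z_iu_i\Big)=\sum_a\frac{z^a}{a!}\,(\partial_u^a\psi)(0).$$
At any fixed place this gives $|\psi_b(z)|_v\le c^{b+1}|z|_v^b$ for some constant $c$, which suffices for finitely many places. So assume that $\p$ is good and that $\Psi$ lies in the $\p$-integral model ${\cal R}$ of $R_k$. If $p>T$, the factorials are units and $c_v=1$ works.

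Let $p\le T$, and take the basis of (\ref{kernel}). For $i>\nu_\p$ we have
$$\partial_{u_i}^p=\partial_{t_i}+p\,{\cal E}_i ,$$
where $t_i$ is an integral vector of $L{\cal V}$, and ${\cal E}_i$ is an operator on ${\cal R}$ which commutes with the invariant derivations. The action of ${\cal V}$ on $R$ is locally unipotent. So there is an integer $m$, depending only on $\Psi$, such that any product of more than $m$ derivations from $L{\cal V}$ kills $\Psi$. It follows that
$$\partial_u^a\psi\in p^{\,q-m}{\cal R},\qquad q=\sum_{i>\nu_\p}\lfloor a_i/p\rfloor .$$
Now $\mathrm{ord}_p(a_i!)\le\lfloor a_i/p\rfloor+a_i/(p(p-1))$. For $i\le\nu_\p$ we use instead $\mathrm{ord}_p(a_i!)\le a_i/(p-1)$, which the norm absorbs. Hence $c_v=p^{\,m+T/(p(p-1))}$ works. The sum of the logarithms over $p\le T$ is $O(T)$, by Chebyshev's bound.

(ii) At a finite place this follows from (i), since the Gauss norm of a polynomial is its supremum on the polydisc $|Z_i|_v\le\rho$.

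At an infinite place, take $\vartheta$ from Lemma \ref{growth}. Since $f$ has order $\ge b$, its coefficients of degree $b$ are those of the entire function $\vartheta(\sum Z_ie_i)f(Z)$. On the polydisc $|Z_i|\le\rho$, the vector $z=\sum Z_ie_i$ has $\|z\|_v\le r$, so that $|z|+|z_A|^2=O(T)$. The function is thus bounded there by $2^{O(T)}\max(1,\rho)^L|P|_v$, and Cauchy's inequality concludes.
\end{proof}

\section{Further ingredients}

\subsection{Auxiliary polynomials}

\begin{Lemma}\label{siegel}
Fix elements $\psi_{\lambda j}\in R_k$, for $1\le\lambda\le N$ and $1\le j\le N'$. Let $e_1,\dots,e_s\in W(\Qb)$, with $s\le r$, and put $\eta=\sum_vn_v\log^+\max_i\|e_i\|_v$. Let $L,T'\le T$ be positive integers with
$$N\binom{L+s}{s}\ \ge\ 2N'\binom{T'-1+s}{s}.$$
Then there is a non-zero tuple $P=(p_\lambda)$ of polynomials in $\Qb[Z_1,\dots,Z_s]$, of degree $\le L$, such that $h(P)\le T\eta+O(T)$ and all the series
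$$f_j=\sum_\lambda p_\lambda(Z)\,\psi_{\lambda j}\Big(\exp\sum_iZ_ie_i\Big)$$
have order $\ge T'$ at $0$.
\end{Lemma}
\begin{proof}
The conditions amount to $M=N'\binom{T'-1+s}{s}$ linear equations in at least $2M$ unknowns. We impose them one at a time, in order of increasing degree.

Let ${\cal S}$ be the solution space at some stage, and $\varphi$ the next linear form, say a coefficient of degree $b$ of $f_j$. On ${\cal S}\otimes\C_v$ the series $f_j$ has order $\ge b$. By Lemma \ref{local}(ii), with $\rho^{-1}=\max(1,\|e_1\|_v,\dots,\|e_s\|_v)$, the restriction of $\varphi$ to this space has norm at most $2^{O(1)}c_v\rho^{-T}$ at infinite places and $c_v\rho^{-T}$ at finite ones.

If $\varphi$ is non-zero on ${\cal S}$, the Pl\"ucker vector of ${\cal S}\cap\ker\varphi$ is the contraction of that of ${\cal S}$ with $\varphi$. Therefore
$$h({\cal S}\cap\ker\varphi)\le h({\cal S})+T\eta+O(T).$$
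The last space has dimension $\ge M$ and height $\le M(T\eta+O(T))$. Apply Fact \ref{absS}.
\end{proof}

\subsection{Almost orthonormal bases}

For $0\neq u\in W(\Qb)$ put $h_T(u)=\sum_vn_v\log\|u\|_v$. This depends only on the line through $u$.

\begin{Lemma}\label{semistable}
There is a constant $c$ such that $h_T(u)\ge-c$ for all large $T$ and all $u\neq 0$.
\end{Lemma}
\begin{proof}
Otherwise, along a sequence of values of $T$, there are vectors $u=u_T$ with $h_T(u)=-\gamma\to-\infty$. Choose a minimal semiabelian subvariety $H\subset B$ whose Lie algebra contains the images of infinitely many $u_T$, and keep only these. As $W\cap L{\cal V}=0$, we have $H\ne0$. Choose $y\in R_k$ which comes from $B$ and is not constant on $H$, and let $c_0$ be given by Fact \ref{zero}. By the minimality of $H$, only finitely many $u_T$ project into the Lie algebra of a proper connected subgroup of $H$ of degree $\le c_0$. We discard them.

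By Lemma \ref{units} we may scale $u$ so that $\log\|u\|_v$ is $0$ at finite places and $-\gamma$ at infinite places, up to errors of total weight $\le 1$. Then
$$\sum_vn_v\log^+\|u\|_v\le1,\qquad\sum_vn_v\log^+\|u\|_v^{-1}\le\gamma+1 .$$
Let $L=\lfloor T/c_0\rfloor$. Apply Lemma \ref{siegel} with $s=N'=1$, $e_1=u$, $T'=2L$ and the four functions $1,y,y^2,y^3$. We get $P\neq0$ with $h(P)=O(T)$, such that the series $f=\sum p_i(Z)y(\exp Zu)^i$ has order $b\ge2L$. By Fact \ref{zero}, $b\le c_0L\le T$.

Estimate the leading coefficient of $f$ by Lemma \ref{local}(ii), with $\rho=\|u\|_v^{-1}$. The product formula gives
$$0\le O(T)-b\gamma+L(\gamma+1)\le O(T)-L\gamma .$$
So $\gamma=O(1)$, a contradiction.
\end{proof}

\begin{Proposition}\label{basis}
For each large $T$ there are a basis $e_1,\dots,e_r$ of $W(\Qb)$ and numbers $\kappa_v\ge1$, with $\sum_vn_v\log\kappa_v=o(\log T)$, such that
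$$\kappa_v^{-1}|Z|_v\le\Big\|\sum_jZ_je_j\Big\|_v\le\kappa_v|Z|_v\qquad\text{for all $v$ and all } Z\in\C_v^r .$$
\end{Proposition}
\begin{proof}
Take the basis of Fact \ref{absM}, so that $\sum_jh_T(e_j)\le\Delta_T+r^2$. By (\ref{volume}) and Lemma \ref{semistable}, each $h_T(e_j)$ is $o(\log T)$. By Lemma \ref{units} we may scale the $e_j$ so that $\sum_vn_v\big|\log\|e_j\|_v\big|=o(\log T)$.

Put $d_v=\prod_j\|e_j\|_v\,/\,\|e_1\wedge\dots\wedge e_r\|_v$, so $d_v\ge1$. The product formula gives
$$\sum_vn_v\log d_v=\sum_jh_T(e_j)-\Delta_T\le r^2 .$$
For $z=\sum Z_je_j$, Cramer's rule and Hadamard's inequality give $|Z_j|_v\le d_v\|z\|_v/\|e_j\|_v$. The upper bound for $\|z\|_v$ follows from the triangle inequality.
\end{proof}

We use $Z=(Z_1,\dots,Z_r)$ as coordinates on $W$, and write $\xi\in\Qb^r$ for the coordinates of $x$. Both depend on $T$. From (\ref{compare}) we obtain
\begin{equation}\label{deep}
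\sum_vn_v\log^+|e_j|_v=O(\log T),\qquad\sum_{v\mid\infty}n_v\log|\xi|_v\le\Big(-\frac12+o(1)\Big)\log T .
\end{equation}

\subsection{A Roth lemma along the exponential}

An element $Q\in\Qb[Z]\otimes R$ is a function on $W\times G_U$. We denote by
$$\hat Q(z)=Q\big(z,\exp(z-x)\big)$$
its restriction to the leaf through $(x,0)$, a holomorphic germ at $z=x$.

\begin{Proposition}\label{roth}
Fix a positive integer $C$ and a finite-dimensional subspace ${\cal H}\subset R$ with a basis. For each large $L$, take the coordinates $Z$ attached to $T=CL$, and let $P\in\Qb[Z]\otimes{\cal H}$ be non-zero, of degree $\le L$ in $Z$. Suppose that $h(P)=o(L\log L)$. Then for all large $L$, the germ $\hat P$ has order $<3L$ at $x$.
\end{Proposition}

\begin{proof}
Suppose that the order is $\ge3L$ for infinitely many $L$, and fix a non-principal ultrafilter on the set of these $L$. In this proof, ``almost all'', $o(\cdot)$ and $O(\cdot)$ refer to the ultrafilter.

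\medskip\noindent
{\bf Step 1.} {\it The locus of $\xi$.}

Let $\Omega$ be the ultrapower of $\Qb$. The classes of sequences of Weil height $o(\log L)$ form an algebraically closed subfield $\Omega_0$. View $\xi$ as a point of $\Omega^r$, let $S$ be its Zariski closure over $\Omega_0$, and let $a=\dim S$.

We claim that $0\in S$. Let $g\in\Omega_0[Z]$ vanish at $\xi$, and suppose that $g(0)\neq0$. At all places $|g(0)|_v\le|g|_v$. At infinite places we also have $|g(0)|_v\le c\,|g|_v|\xi|_v$, with $c$ depending only on $r$ and $\deg g$; this is trivial if $|\xi|_v>1$, and follows from $g(0)=g(0)-g(\xi)$ otherwise. The product formula gives
$$0\le h(g)+O(1)+\sum_{v\mid\infty}n_v\log|\xi|_v ,$$
contrary to (\ref{deep}). This proves the claim. As $\xi\neq0$, it follows that $a\ge1$.

A fixed rational linear change of the coordinates $Z$ does not affect (\ref{deep}) or the hypotheses. After such a change, $S$ is finite over the space of $Z'=(Z_1,\dots,Z_a)$. In particular,
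\begin{equation}\label{generic}
\xi_1,\dots,\xi_a\ \text{ are algebraically independent over }\Omega_0 .
\end{equation}
For $i>a$, let $g_i\in\Omega_0[Z'][Z_i]$ be the monic minimal polynomial of $\xi_i$. Put $J=\prod_{i>a}\partial g_i/\partial Z_i$, so that $J(\xi)\ne0$. The polynomial vector fields
$$\delta_j=J\frac{\partial}{\partial Z_j}-\sum_{i>a}J\,\frac{\partial g_i/\partial Z_j}{\partial g_i/\partial Z_i}\,\frac{\partial}{\partial Z_i}\qquad(1\le j\le a)$$
kill all the $g_i$.

Choose representatives for the coefficients of the $g_i$ and of a set of equations of $S$. Dimension and absolute irreducibility are constructible conditions on coefficients. So for almost all $L$ we get an irreducible variety $S_L\subset W$ over $\Qb$, of dimension $a$, which contains $0$ and $x$ and is a component of the zero set of the $g_i$. It is finite of bounded degree over the $Z'$-space. Where $J\ne0$, and in particular at $x$, it is smooth, $Z'$ is a system of local coordinates, and the $\delta_j$ span its tangent space. Let $K_L=\Qb(S_L)$.

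\medskip\noindent
{\bf Step 2.} {\it Restriction to $S_L$.}

Choose a multi-index $\alpha$ of least length such that $P_1=\frac1{\alpha!}\partial_Z^\alpha P$ does not vanish identically on $S_L\times G_U$. Then $|\alpha|\le L$ and $h(P_1)\le h(P)+O(L)$. By Leibniz's rule and the minimality of $|\alpha|$, the germs $\hat P_1$ and $\frac1{\alpha!}\partial_Z^\alpha\hat P$ agree on $S_L$. So the restriction of $\hat P_1$ to $S_L$ has order $\ge2L$ at $x$.

\medskip\noindent
{\bf Step 3.} {\it There are no invariant ideals.}

The derivations ${\cal D}_j=\delta_j+\sum_i\delta_j(Z_i)\,\partial_{e_i}$ act on $\Qb[Z]\otimes R$ and on $K_L\otimes R$, and satisfy $\widehat{{\cal D}_jQ}=\delta_j\hat Q$. We claim that a non-zero ideal $I\subset K_L\otimes R$ which is stable under all the ${\cal D}_j$ is the unit ideal.

Suppose not. Let $z_0\in S_L(\C)$ be generic over $\Qb$. Then $I$ has a zero $(z_0,g_0)$ with $g_0\in G_U(\C)$. Take $0\ne Q\in I$. All iterated derivatives of $Q$ vanish at $(z_0,g_0)$, so
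$$Q\big(z,g_0+\exp(z-z_0)\big)=0\qquad\text{for $z\in S_L$ near $z_0$.}$$
Since $S_L$ is irreducible, it contains an irreducible complex curve $\Gamma$ through $0$, $x$ and $z_0$. As $Q(z_0,\cdot)\ne0$, the function $Q$ is non-zero on $\Gamma\times G_U$. This contradicts Fact \ref{ALW}.

\medskip\noindent
{\bf Step 4.} {\it Elimination of the group variables.}

Let $K^*$ be the ultraproduct of the $K_L$. The ${\cal D}_j$ act on the Noetherian ring $K^*\otimes_{\Qb}R$, and $P_1$ defines an element of this ring. The ideal generated by all the iterated derivatives of $P_1$ is generated by those of order $\le k_0$, for some $k_0$. Its stability under the ${\cal D}_j$ is expressed by finitely many identities, which hold in $K_L\otimes R$ for almost all $L$. By Step 3, the derivatives of $P_1$ of order $\le k_0$ therefore generate the unit ideal of $K_L\otimes R$, for almost all $L$.

These derivatives have bounded degree in a fixed set of generators of $R$. By the effective Nullstellensatz, $1$ is a $K_L$-linear combination of elements $Q_1,\dots,Q_m$, where $m$ is bounded and each $Q_i$ is one of these derivatives multiplied by a monomial of bounded degree in the generators. We may take the $Q_i$ linearly independent over $K_L$.

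The $Q_i$ lie in $\Qb[Z]\otimes R'$ for a fixed finite-dimensional $R'\subset R$. Their coordinates in a fixed basis of $R'$ are polynomials of degree $L+O(1)$. By (\ref{deep}), their coefficients are bounded by $\mu_v|P_1|_v$, with $\sum_vn_v\log\mu_v=O(\log L)$. Let $\Delta\in\Qb[Z]$ be an $m\times m$ minor of this coordinate matrix which is non-zero on $S_L$. Then
$$\deg\Delta=O(L),\qquad h(\Delta)=o(L\log L).$$
By Cramer's rule, $\Delta=\sum_i\Delta_iQ_i$ on $S_L\times G_U$, for some $\Delta_i\in\Qb[Z]$. Restricting to the leaf and using Step 2, we see that $\Delta|_{S_L}$ has order at least $2L-k_0\ge L$ at $x$.

\medskip\noindent
{\bf Step 5.} {\it The product theorem.}

Let $N$ be the norm of $\Delta$ from $K_L$ to $\Qb(Z')$. It is a non-zero polynomial in $Z'$. Its value at a general point is the product of the values of $\Delta$ at the boundedly many points of $S_L$ above it. The coordinates of these points are roots of the monic polynomials $g_i$, whose degrees are bounded and whose coefficients lie in $\Omega_0$. This has three consequences.

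First, $\deg N=O(L)$. Second, above the unit polydisc of $\C_v^a$ the roots are bounded by numbers $\mu'_v\ge1$ with $\sum_vn_v\log\mu'_v=o(\log L)$. The coefficients of $N$ are bounded by its supremum on that polydisc, so
$$h(N)\le O\big(h(\Delta)\big)+O(L)\Big(1+\sum_vn_v\log\mu'_v\Big)=o(L\log L).$$
Third, near $\xi'=(\xi_1,\dots,\xi_a)$ one factor of the product is $O(|Z'-\xi'|^L)$ and the others are bounded. So $N$ has order $\ge L$ at $\xi'$.

Fact \ref{prod} now gives, for almost all $L$, a non-zero polynomial $g$ of bounded degree with $g(\xi')=0$ and $h(g)=o(\log L)$. Dividing $g$ by one of its coefficients, we get a non-zero element of $\Omega_0[Z']$ which vanishes at $\xi'$. This contradicts (\ref{generic}).
\end{proof}

\section{Proof of the main result}

\subsection{Proof of Theorem \ref{tech}}

The points $\exp(x)$ and $\theta=\exp(-x)$ have the same field of definition. We suppose that its transcendence degree $t$ is less than $n=\dim G$, and seek a contradiction with Proposition \ref{roth}.

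\medskip\noindent
{\bf The construction.} Choose algebraically independent $y_1,\dots,y_n\in R_k$. The functions $y_i(g+g')$ on $G_U\times G_U$ are defined over $k$ and regular at $(\theta,0)$. So we can write
$$y_i(g+g')=\frac{a_i(g,g')}{b(g,g')},\qquad a_i,\,b\in R_k\otimes_kR_k,\quad b(\theta,0)\ne0 .$$
Let $D$ be a positive integer, and let ${\cal H}$ be spanned by the $(D+1)^n$ monomials $y^\lambda$ with $0\le\lambda_i\le D$. The function $b(g,g')^{nD}y^\lambda(g+g')$ is a polynomial of degree $O(D)$ in fixed generators of $R_k\otimes_kR_k$. The values at $\theta$ of the polynomials of degree $O(D)$ in the generators of $R_k$ span a $k$-space of dimension $N'\le cD^t$, with $c$ independent of $D$. If $\omega_1,\dots,\omega_{N'}\in\C$ is a basis of this space, then
\begin{equation}\label{addition}
b(\theta,g')^{nD}\,y^\lambda(\theta+g')=\sum_{j=1}^{N'}\omega_j\,\psi_{\lambda j}(g'),\qquad\psi_{\lambda j}\in R_k .
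\end{equation}

Put $d=[k:\Q]$ and $C=9d$. Since $t<n$, we can fix $D$ so that $(D+1)^n\ge2C^rN'$. Let $L$ be large, let $T=CL$, and take the basis $e_1,\dots,e_r$ of Proposition \ref{basis}. We have $\binom{T+r}{r}\le C^r\binom{L+r}{r}$, so Lemma \ref{siegel} applies to the $\psi_{\lambda j}$, with $s=r$, $T'=T$ and $\eta=o(\log T)$. It provides
$$0\neq P=\sum_\lambda p_\lambda(Z)\,y^\lambda\in\Qb[Z]\otimes{\cal H},\qquad\deg_ZP\le L,\qquad h(P)=o(L\log L),$$
such that all the series $\sum_\lambda p_\lambda(Z)\psi_{\lambda j}(\exp\sum Z_ie_i)$ have order $\ge T$ at $0$.

Let $K\supset k$ be a number field over which $P$ and the $e_j$ are defined. Let $\gamma$ be a Taylor coefficient of order $\le3L$ of
$$\hat P(z)=\sum_\lambda p_\lambda(z)\,y^\lambda\big(\exp(z-x)\big)$$
at $z=x$, in the coordinates of the fixed basis $w_1,\dots,w_r$. Since the leaf passes through $(x,0)$, we have $\gamma\in K$. We estimate $\gamma$ at every place.

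\medskip\noindent
{\bf Finite places.} Put $\beta_v=\max(1,\|x\|_v,\|w_1\|_v,\dots,\|w_r\|_v)$. By (\ref{compare}) and Mertens' estimate,
$$\sum_{v\nmid\infty}n_v\log\beta_v\le\log T+O(1).$$
By Proposition \ref{basis}, the Taylor coefficients of $p_\lambda$ at $x$ are at most $(\kappa_v\beta_v)^L|P|_v$. Apply Lemma \ref{local}(i) to the $y^\lambda$: the coefficients of order $\le3L$ of $y^\lambda(\exp z)$ are at most $c_v\beta_v^{3L}$. Hence
\begin{equation}\label{est1}
|\gamma|_v\le c_v\,\beta_v^{4L}\,\kappa_v^L\,|P|_v .
\end{equation}

\medskip\noindent
{\bf Infinite places.} Let $v$ be given by an embedding $\iota:K\to\C$. On the ball $\|z\|_v\le1$, the conjugates of the $p_\lambda$ are bounded by $2^{O(T)}\kappa_v^L|P|_v$. Let $\Pi$ be a small polydisc about $\iota(x)$, independent of $T$, near which the conjugates of the $y^\lambda(\exp(z-x))$ are holomorphic. By (\ref{compare}), $\|z\|_v=O(T^{-1/2})$ on $\Pi$. Cauchy's inequality on $\Pi$ gives
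\begin{equation}\label{est2}
|\gamma|_v\le2^{O(T)}\kappa_v^L\,|P|_v .
\end{equation}

Suppose now that $\iota$ extends the inclusion $k\subset\C$. The places so obtained have total weight at least $1/d$. The number $\iota(\gamma)$ is a Taylor coefficient at $x$ of
$$f(z)=\sum_\lambda p_\lambda^\iota(z)\,y^\lambda(\theta+\exp z).$$
The vanishing conditions imposed on $P$ are preserved by $\iota$. By (\ref{addition}), and because $b(\theta,0)\neq0$, the function $f$ has order $\ge T$ at $z=0$.

Take $\vartheta$ from Lemma \ref{growth}, for the functions $y^\lambda$. Then $\vartheta(z-x)f(z)$ is entire on $W(\C)$, has order $\ge T$ at $0$, and is bounded by $2^{O(T)}\kappa_v^L|P|_v$ on the ball $\|z\|_v\le1$. The Schwarz lemma improves this bound by the factor $\|z\|_v^T$, which is at most $2^{O(T)}T^{-T/2}$ on $\Pi$. We may assume that $|\vartheta(z-x)|\ge1/2$ on $\Pi$. So at these places
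\begin{equation}\label{est3}
|\gamma|_v\le T^{-T/2}\,2^{O(T)}\kappa_v^L\,|P|_v .
\end{equation}

\medskip\noindent
{\bf Conclusion.} If $\gamma\ne0$, the product formula and (\ref{est1}), (\ref{est2}), (\ref{est3}) give
\begin{align*}
0&\le h(P)+L\sum_vn_v\log\kappa_v+O(T)+4L\log T-\frac{T}{2d}\log T\\
&=\Big(4-\frac92+o(1)\Big)L\log T .
\end{align*}
This is false for large $L$, and the bound is uniform in the choice of $\gamma$. So for all large $L$ the germ $\hat P$ has order $>3L$ at $x$. This contradicts Proposition \ref{roth}. Theorem \ref{tech} is proved, and with it Theorem \ref{main} and its corollaries. \qed

\subsection{On the hypothesis $({\bf HW})$}

The constant in $({\bf HW})$ is a threshold. Fact \ref{absM} and Lemma \ref{semistable}, whose proof does not use $({\bf HW})$, show that $\Delta_T\ge-O(1)$ for every $W$. So whenever $({\bf HW})$ holds, it holds with equality. The proof needs this exact balance, because Proposition \ref{roth} requires $h(P)=o(L\log L)$.

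Let $E/\Q$ be an elliptic curve without complex multiplication, and let $W=LE$. The ordinary primes have density one \cite{Se}, so the left side of $({\bf HW})$ is asymptotic to $\log T$, twice the permitted value. The present method therefore does not decide whether $\wp(\alpha_1)$ and $\wp(\alpha_2)$ are algebraically independent for such a curve and $\Q$-linearly independent algebraic numbers $\alpha_1,\alpha_2$.

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups, Amer. J. Math. 94 (1972), 1195--1204.

\bibitem{Be1} C. Bertolin, A conjecture in Schanuel style for 1-motives, arXiv:2509.08700.

\bibitem{Be2} C. Bertolin, Algebraic independence of the exponential and Weierstrass $\wp$-functions, arXiv:2609.15294.

\bibitem{BW} C. Bertolin and M. Waldschmidt, Variations on Schanuel's Conjecture for elliptic and quasi-elliptic functions I: the split case, arXiv:2504.14048.

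\bibitem{BP} D. Bertrand and A. Pillay, A Lindemann-Weierstrass theorem for semi-abelian varieties over function fields, J. Amer. Math. Soc. 23 (2010), 491--533. Statements are numbered as in arXiv:0810.0383.

\bibitem{Bo} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem{CC} D. V. Chudnovsky and G. V. Chudnovsky, Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem{Ch} G. V. Chudnovsky, Algebraic independence of the values of elliptic function at algebraic points, Invent. Math. 61 (1980), 267--290.

\bibitem{DP} S. David and P. Philippon, Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores, Ann. Scuola Norm. Sup. Pisa 28 (1999), 489--543.

\bibitem{Ev} J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, Acta Arith. 73 (1995), 215--248.

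\bibitem{Fa} G. Faltings, Diophantine approximation on abelian varieties, Ann. of Math. 133 (1991), 549--576.

\bibitem{La} W. M. Lawton, Joint distribution of leftmost digits in positional notation and Schanuel's conjecture, arXiv:2603.03110.

\bibitem{Ma} D. Masser, Specializations of endomorphism rings of abelian varieties, Bull. Soc. Math. France 124 (1996), 457--476.

\bibitem{OAI} OpenAI, {\it Schanuel's conjecture} and {\it Monodromy and algebraic relations among periods}, preprints, December 2026.

\bibitem{Ph83} P. Philippon, Vari\'et\'es ab\'eliennes et ind\'ependance alg\'ebrique II, Invent. Math. 72 (1983), 389--405.

\bibitem{Ph86} P. Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, Bull. Soc. Math. France 114 (1986), 355--383; errata and addenda, 115 (1987), 397--398.

\bibitem{RT} D. Roy and J. L. Thunder, An absolute Siegel's lemma, J. reine angew. Math. 476 (1996), 1--26.

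\bibitem{Se} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem{Wa} M. Waldschmidt, Nombres transcendants et groupes alg\'ebriques, Ast\'erisque 69--70 (1979).

\bibitem{Wu} G. W\"ustholz, \"Uber das Abelsche Analogon des Lindemannschen Satzes I, Invent. Math. 72 (1983), 363--388.

\bibitem{Xi} L. Xiang, Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values, arXiv:2612.21001.

\bibitem{Zh} S. Zhang, Positive line bundles on arithmetic varieties, J. Amer. Math. Soc. 8 (1995), 187--221.

\end{thebibliography}

\end{document}
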